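\documentclass[12pt,a4paper]{amsart}
\usepackage{hyperref,fullpage,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Construction}[Theorem]{Construction}
\newtheorem{Setting}[Theorem]{Setting}

\newcommand{\Lr}{\mathcal{L}_{\rm ring}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Function fields over large fields]{Definable valuations and elementary equivalence of function fields over large fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
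We study function fields of arbitrary transcendence degree over a large field $k$ of characteristic zero.
If $k$ is neither algebraically closed nor real closed, we show that all divisorial valuation rings are existentially definable,
and that each function field is determined up to $k$-isomorphism by a single sentence with constants from $k$.
The latter also holds for formally real function fields over real closed fields.
In particular, this solves the elementary equivalence versus isomorphism problem, with constants,
over $\QQ_p$ and over higher dimensional local fields of characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}

The problem of recovering a function field from its first-order theory was studied by Duret \cite{Duret} and Pierce \cite{Pierce}
for curves over algebraically closed fields.
Pop \cite{Pop02} posed it in all dimensions, as the {\em elementary equivalence versus isomorphism problem},
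and solved it for function fields of general type over algebraically closed fields, number fields and finite fields.
Continuing work of Rumely \cite{Rumely}, Scanlon \cite{Scanlon} and Pop \cite{Pop17},
Dittmann and Pop \cite{DP} proved that every finitely generated field of characteristic not $2$
is singled out among all finitely generated fields by one sentence of the ring language $\Lr$.
In \cite[\S1.1]{DP} they raise the same problem for fields finitely generated over $\mathbb{C}$, $\mathbb{R}$ and $\QQ_p$.

These three base fields are {\em large}, as are all fields with a nontrivial henselian valuation and all pseudo-algebraically closed fields.
In a function field over a large field, Poonen and Pop \cite{PP} defined the field of constants and,
under a cohomological assumption, algebraic dependence.
What is missing for the isomorphism problem is a definition of valuations.
For curves there is the following result \cite[Theorem I]{BDD}, see also \cite{MS}:

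\begin{Theorem}[Becher--Daans--Dittmann]\label{thm:BDD}
Let $k$ be a large field such that $k(\sqrt{-1})$ has a separable quadratic extension, and let $K$ be a function field in one variable over $k$.
Then the valuation rings of $K$ containing $k$ are uniformly $\exists$-definable.
\end{Theorem}

Both \cite{DP} and \cite{BDD} rest on local-global principles for Pfister forms.
In this note we use a different method, which works in every dimension and puts no parity condition on the extensions of $k$.
Our main result is the following (see Theorem \ref{thm:sentence} for a more precise version):

\begin{Theorem}\label{thm:iso}
Let $k$ be a large field of characteristic zero that is not algebraically closed, and let $K$ be a function field over $k$.
If $k$ is real closed, assume that $K$ is formally real.
Then there is an $\Lr(k)$-sentence that holds in a function field $L$ over $k$ if and only if $L$ is $k$-isomorphic to $K$.
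\end{Theorem}

This covers all function fields over $\QQ_p$, for every prime $p$, and the formally real ones over $\mathbb{R}$.
The only constants in the sentence are the coefficients of an equation for $K$.
If $k$ is algebraic over $\QQ$, already the theory of $K$ without constants determines $K$ (Corollary \ref{cor:pure}).
On the way we define valuations in all dimensions, by formulas that depend on the valuation:

\begin{Theorem}\label{thm:val}
Let $k$ be a large field of characteristic zero that is not algebraically closed, and let $w$ be a divisorial valuation on a function field $K$ over $k$.
If $k$ is real closed, assume that the residue field of $w$ is formally real.
Then $\OO_w$ is $\exists$-definable in $K$ with parameters.
\end{Theorem}

We also obtain algebraic dependence without the cohomological assumption of \cite{PP}:

\begin{Theorem}\label{thm:alg}
For $K$ as in Theorem \ref{thm:iso}, every finitely generated $k$-subalgebra of $K$ is definable with parameters,
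and so is algebraic dependence over $k$ for tuples of any given length.
\end{Theorem}

Our definition of valuation rings resembles the way Fehm and Prestel \cite[\S3]{FP}, developing a formula of Julia Robinson, define a discrete henselian valuation ring.
They write it as a union of sets such as
$$
 R_a=\{x : (\exists y)(y^p=1+ax^p)\}
$$
over a definable set of parameters $a$. Hensel's lemma bounds these sets from below, and values modulo $p$ provide a bound from above.
A function field is not henselian, but over a large field one can apply Hensel's lemma to the {\em coefficients} of the unknown functions,
provided there are enough unknowns.
In the role of $y^p$ we have a sum of norm forms of some high degree $m$.
In transcendence degree $n$, a constant multiple of $m^n$ unknowns is enough for Hensel's lemma,
whereas an extension of $k$ of degree $m$ leaves room for about $m^{n+1}$ unknowns before we lose control of values modulo $m$.

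Comparing coefficients, and combining norm forms with monomials, are devices from the theory of $C_i$-fields \cite{Lang}.
A tangent space computation for sums of powers that is related to ours appears in \cite{FOS},
and the passage from a large field to its Laurent series field is also used in \cite{BDD}.
The route from valuations through a coding of finite sequences to a single sentence follows the general plan of \cite{Rumely,Scanlon,DP}.

Function fields over algebraically closed fields, and non-real function fields over real closed fields, are not covered by our method.
Some examples and an application to Hilbert's tenth problem are collected in Section \ref{sec:examples}.

\section{Sums of norms over large fields}

From now on all fields have characteristic zero, and $\NN=\{0,1,2,\dots\}$.

\begin{Definition}
A {\bf function field} over $k$ is a finitely generated extension $K$ of transcendence degree $n\geq1$ in which $k$ is algebraically closed.
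For a valuation $w$ on $K$ we write $\OO_w$, $\mm_w$ and $\bar{K}_w$ for its ring, maximal ideal and residue field.
It is {\bf divisorial} if it is trivial on $k$ and $\bar{K}_w$ has transcendence degree $n-1$ over $k$.
Then its value group is $\ZZ$ and $\bar{K}_w$ is finitely generated over $k$.
The field $k$ is {\bf large} if it is existentially closed in $k((\eps))$.
Equivalently, on every smooth irreducible $k$-variety the set of $k$-points is empty or Zariski dense.
Finite extensions of large fields are large, see \cite[\S1]{Pop96}.
\end{Definition}

If $K$ is a function field over $k$ and $k'|k$ is finite, then $K\otimes_kk'$ is a function field over $k'$.
By choosing a basis, formulas about $K\otimes_kk'$ translate into formulas about $K$, and existential formulas remain existential.
We need the following from \cite{PP}, where the second statement is part of the proof of the first, cf.\ also \cite{Koenigsmann}:

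\begin{Proposition}[Poonen--Pop]\label{prop:PP}
There is a parameter-free $\Lr$-formula that defines $k$ in $K$ for every function field $K$ over every large field $k$.
In each such $K$, the field $k$ is also $\exists$-definable with parameters.
\end{Proposition}

Hensel's lemma enters in the following form:

\begin{Lemma}\label{lem:hensel}
Let $k$ be large and let $\Psi\colon V'\to V$ be a polynomial map of finite dimensional $k$-vector spaces with $\Psi(0)=0$ and surjective linear part.
Then for every $s\in V$ there exist $\eps\in k^\times$ and $\eta\in V'$ with $\Psi(\eta)=\eps s$.
\end{Lemma}

\begin{proof}
Restricting to a subspace of $V'$, we may assume that the linear part is bijective.
Then Hensel's lemma solves $\Psi(\eta)=\eps s$ over $k[[\eps]]$.
So the system $\Psi(\eta)=\eps s$, $\eps\neq0$ in the unknowns $\eta,\eps$ has a solution over $k((\eps))$, hence over $k$.
\end{proof}

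\begin{Setting}\label{setting}
Let $K=k(t_1,\dots,t_n,\theta)$ be a function field of transcendence degree $n$ over a large field $k$, where $F(t,\theta)=0$
for an irreducible $F\in k[T_1,\dots,T_n,Y]$ that is monic of degree $r$ in $Y$ and has degree at most $e$ in each $T_i$.
Let $E=k(\xi)$ be an extension of degree $m$, and assume that we are in one of two cases:
\begin{enumerate}
\item $m\geq 3^n+2$,
\item $k$ is real closed, $\xi=\sqrt{-1}$ and $m=2$.
\end{enumerate}
We denote by $\mu$ the minimal polynomial of $\xi$ over $k$, and by $N$ and ${\rm Tr}$ the norm and trace from $K\otimes_kE$ to $K$.
\end{Setting}

Every function field has such a presentation.
If $k$ is neither algebraically closed nor real closed, then by the Artin--Schreier theorem
$k$ and all its finite extensions have extensions of arbitrarily large finite degree, so case (1) can be arranged.

\begin{Construction}\label{con:Phi}
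For each nonempty $S\subseteq\{1,\dots,n\}$ take a set $J_S$ with $2(2m-1)^{|S|-1}$ elements, and let $J$ be the disjoint union of the $J_S$.
In case (1) choose pairwise distinct monomials $c_j$, $j\in J_S$, of the form
$$
 \prod_{i\in S}t_i^{\alpha_i},\qquad 1\leq\alpha_i\leq m-2.
$$
There are enough of these, since $2m-1\leq3(m-2)$ and $2\cdot3^{|S|-1}\leq m-2$.
In case (2) let $c_j=1$ for all $j$. For $u\in(K\otimes_kE)^J$ put
$$
 \Phi(u)=1+\sum_{j\in J}c_jN(u_j).
$$
\end{Construction}

\begin{Lemma}\label{lem:values}
Let $v$ be a valuation on $K$, trivial on $k$, with residue field $k$ and value group $\ZZ^n$, such that $v(t_1),\dots,v(t_n)$ is the standard basis.
Then, for every $u$, we have $\Phi(u)\neq0$, and the last coordinate of $v(\Phi(u))$ is not congruent to $-1$ modulo $m$.
\end{Lemma}

\begin{proof}
In the basis $1,\xi,\dots,\xi^{m-1}$, the norm is a form of degree $m$ over $k$ without nontrivial zero over the residue field $k$.
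So if $u_j\neq0$, then $v(N(u_j))$ is $m$ times the least value of a coordinate of $u_j$.
In case (1), the values of the nonzero summands of $\Phi(u)$ are therefore pairwise distinct modulo $m$.
Thus $v(\Phi(u))$ is one of them, and its last coordinate is congruent to one of $0,\dots,m-2$.
In case (2), $\Phi(u)$ is a nontrivial sum of squares and the residue field is formally real, so $v(\Phi(u))\in2\ZZ^n$.
\end{proof}

Let $A_d\subseteq k[t]$ be the space of polynomials of degree at most $d$ in {\em each} variable, with $A_d=0$ for $d<0$.
We filter $B=k[t,\theta]$ by the finite dimensional spaces
$$
 B_d=\bigoplus_{\rho=0}^{r-1}\theta^\rho A_{d-\rho e}.
$$
The equation $F(t,\theta)=0$ shows that $\theta^\rho A_{d-\rho e}\subseteq B_d$ for all $\rho\geq0$, hence $B_dB_{d'}\subseteq B_{d+d'}$.
By a monomial of $B$ we mean an element $\theta^\rho t^\beta$ with $\rho<r$ and $\beta\in\NN^n$.

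\begin{Proposition}\label{prop:deform}
For arbitrarily large $d$ there exists $Q\in A_{d+2m}$ with $Q(0)\neq0$ and the following property:
For all $i\in\{1,\dots,n\}$ and $s\in t_i^mB_d$ there are $\eps\in k^\times$ and $u\in(K\otimes_kE)^J$ with
$$
 \Phi(u)=Q+\eps s.
$$
\end{Proposition}

\begin{proof}
Let $\lambda$ be any integer such that $D=2(m-1)\lambda$ satisfies $D/2\geq m+re$, and let $d=mD-m$.
For nonempty $S$ put
$$
 g_S=\prod_{i\in S}t_i^m,\qquad y_S=t_{\min S}^{D/2}.
$$
There are exactly $|J_S|$ monomials in the $t_i$, $i\in S$, in which the exponent of $t_{\min S}$ is $0$ or $D/2$
and the other exponents lie in $\{0,\lambda,2\lambda,\dots,D\}$. List them as $M_j$, $j\in J_S$, and let
$$
 a_j=M_j\cdot(y_S-\xi)\in A_D\otimes_kE,\qquad Q=\Phi(a)\in A_{mD+m}=A_{d+2m}.
$$
Then $Q(0)=1$ in case (1) and $Q(0)\geq1$ in case (2).

Write $N(a_j+\eta)=N(a_j)+\sum_{\nu=1}^mN_\nu(a_j,\eta)$, where $N_\nu$ is a form over $k$ of degree $m-\nu$ in the coordinates of $a_j$
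and of degree $\nu$ in those of $\eta$. For $j\in J_S$ and $\eta_j\in B_{D-m}\otimes_kE$ we get
\begin{equation}\label{eq:expand}
 c_jN\Big(a_j+\frac{g_S}{c_j}\eta_j\Big)-c_jN(a_j)=g_S\sum_{\nu=1}^m\Big(\frac{g_S}{c_j}\Big)^{\nu-1}N_\nu(a_j,\eta_j).
\end{equation}
Since $g_S/c_j\in A_m$ and $m(\nu-1)+(m-\nu)D+\nu(D-m)=d$, every term of the sum on the right lies in $B_d$.
Adding up (\ref{eq:expand}) over all $j\in J$ thus gives a polynomial map
$$
 \Psi\colon(B_{D-m}\otimes_kE)^J\longrightarrow V:=\sum_{S\neq\emptyset}g_SB_d
$$
such that $\Psi(0)=0$ and each $Q+\Psi(\eta)$ is a value of $\Phi$.
As $t_i^mB_d\subseteq V$, by Lemma \ref{lem:hensel} it remains to prove that the image $V_0$ of the linear part of $\Psi$ is all of $V$.

The linear part of (\ref{eq:expand}) is
$$
 g_SN_1(a_j,\eta_j)=g_S\,{\rm Tr}\Big(\eta_j\frac{N(a_j)}{a_j}\Big)=g_SM_j^{m-1}\,{\rm Tr}\Big(\eta_j\frac{\mu(y_S)}{y_S-\xi}\Big).
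$$
The map $b\mapsto{\rm Tr}_{E|k}(b\mu(Y)/(Y-\xi))$ from $E$ to the polynomials over $k$ of degree less than $m$ is injective,
because substituting $Y=\xi$ gives $b\mu'(\xi)$. Hence it is bijective, and so
$$
 g_SM_j^{m-1}y_S^\nu B_{D-m}\subseteq V_0\qquad\mbox{for }j\in J_S\mbox{ and }0\leq\nu<m.
$$
As $(m-1)\lambda=D/2$, the products $M_j^{m-1}y_S^\nu$ run through all monomials in the $t_i$, $i\in S$,
whose exponents are multiples of $D/2$ between $0$ and $(m-1)D$.

We now show $g_SB_d\subseteq V_0$ by descending induction on $|S|$. Let $\theta^\rho t^\beta$ be a monomial in $B_d$.
If $\beta_i\geq m$ for some $i\notin S$, then $g_S\theta^\rho t^\beta\in g_{S\cup\{i\}}B_d\subseteq V_0$.
Otherwise put $d'=D-m-\rho e$, so that $d'\geq D/2\geq m$ and $\beta_i\leq(m-1)D+d'$ for all $i$.
For $i\in S$ let $\gamma_i$ be the largest multiple of $D/2$ not exceeding $\min\{\beta_i,(m-1)D\}$, and for $i\notin S$ let $\gamma_i=0$.
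Then $t^\gamma$ is one of the products above, and $0\leq\beta_i-\gamma_i\leq d'$ for all $i$.
Therefore $g_S\theta^\rho t^\beta\in g_St^\gamma B_{D-m}\subseteq V_0$.
\end{proof}

\section{Divisorial valuations in the ring language}

In this section we prove Theorem \ref{thm:val}. We stay in Setting \ref{setting} and first treat rational points.

\begin{Definition}
Let $U\subseteq{\rm Spec}\,B\subseteq\mathbb{A}^{n+1}_k$ be the smooth variety given by $F=0$ and $\partial F/\partial Y\neq0$.
For $P\in U(k)$ let $\OO_P$ be its local ring, with maximal ideal $\mm_P$.
The completion of $\OO_P$ is $k[[t_1-t_1(P),\dots,t_n-t_n(P)]]$.
Assigning to a power series its lexicographically least exponent gives a valuation $v_P$ on $K$ with value group $\ZZ^n$ and residue field $k$, which dominates $\OO_P$.
Here the first coordinate is the most significant one, so $v_P(t_n-t_n(P))$ is the least positive value.
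\end{Definition}

Fix $P\in U(k)$. Replacing $t$ by $t-t(P)$ changes neither $r$ nor $e$.
We make this replacement, also in Construction \ref{con:Phi}, and so assume $t(P)=0$ up to the end of the proof of Proposition \ref{prop:point}.
For $Q\in K^\times$ define
$$
 R_Q=\Big\{z\in K\;:\;\bigwedge_{\nu=0}^{m-1}(\exists\eps\in k^\times)(\exists u)\big(\Phi(u)=Q\cdot(1+\eps t_n^\nu z)\big)\Big\},
$$
where $u$ ranges over $(K\otimes_kE)^J$. Let $R=\bigcup_{Q\in K^\times}R_Q$, let $h=5m+re$, and form the sumset
$$
 I=\sum_{i=1}^n\;\sum_{\alpha\in\{0,\dots,h\}^n}t^\alpha t_i^mR.
$$
Finally, let $W=\bigoplus_{\rho<r}\theta^\rho A_{2m-1}\subseteq B_{2m+re}$.

\begin{Lemma}\label{lem:upper}
$I\subseteq\mm_{v_P}$.
\end{Lemma}

\begin{proof}
Write $v=v_P$ and let $z\in R_Q$. Suppose that $v(t_n^{m-1}z)<0$. Then for $\nu=0,\dots,m-1$ and $\eps\in k^\times$,
$$
 v(Q\cdot(1+\eps t_n^\nu z))=v(Q)+v(z)+\nu v(t_n).
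$$
For some $\nu$ the last coordinate of this is $-1$ modulo $m$, contrary to Lemma \ref{lem:values}.
So $v(t_n^{m-1}z)\geq0$, and $v(t_i)\geq v(t_n)>0$ gives $v(t^\alpha t_i^mz)>0$.
\end{proof}

\begin{Lemma}\label{lem:lower}
Let $d\geq m+re$ and $Q$ be as in Proposition \ref{prop:deform}.
For every $s\in B_d$ there is $s_0\in W$ with $s/Q\in s_0+I$ and $s(P)=s_0(P)Q(0)$.
\end{Lemma}

\begin{proof}
If $b\in B_{d-m}$, then $t_n^\nu t_i^mb\in t_i^mB_d$ for all $\nu<m$, so $t_i^mb/Q\in R_Q$ by Proposition \ref{prop:deform}.

Let $\mathfrak{a}$ be the ideal of $B$ generated by $t_1^{2m},\dots,t_n^{2m}$.
Then $B=W\oplus\mathfrak{a}$, and $Q$ is a unit modulo $\mathfrak{a}$ because $Q(0)\neq0$.
Choose $s_0\in W$ with $s-s_0Q\in\mathfrak{a}$. In particular, $s(P)=s_0(P)Q(0)$.
The element $s-s_0Q$ is a linear combination of monomials in $B_{d+4m+re}=B_{d-m+h}$, each divisible by some $t_i^{2m}$.
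Divide such a monomial by $t_i^{2m}$, and then lower the exponent of each of $t_1,\dots,t_n$ by $h$, or to $0$ if it is less than $h$.
Since $d-m\geq re$, the result lies in $B_{d-m}$. Collecting terms, we find $b_{i,\alpha}\in B_{d-m}$ with
$$
 \frac{s}{Q}-s_0=\sum_{i,\alpha}t^\alpha t_i^m\cdot\frac{t_i^mb_{i,\alpha}}{Q}\in I.
$$
\end{proof}

\begin{Proposition}\label{prop:point}
There are sets $I_P\subseteq K$, for $P\in U(k)$, with
$$
 \mm_P\subseteq I_P\subseteq\mm_{v_P},
$$
such that the relation $z\in I_P$ between $z\in K$ and $P\in U(k)$ is defined by an $\exists$-formula in $\Lr$ with a predicate for $k$.
The predicate occurs only positively, and the parameters are $t$, $\theta$ and elements of $k$.
\end{Proposition}

\begin{proof}
Let
$$
 I_P=\Big\{\frac{s_0+y}{s_0'+y'}\;:\;s_0,s_0'\in W,\ s_0(P)=0,\ s_0'(P)\neq0,\ y,y'\in I\Big\}.
$$
By Lemma \ref{lem:upper}, the numerators lie in $\mm_{v_P}$ and the denominators are units of $\OO_{v_P}$, so $I_P\subseteq\mm_{v_P}$.
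Given $z\in\mm_P$, write $z=s/s'$ with $s,s'\in B$, $s(P)=0$ and $s'(P)\neq0$.
Choose $d$ in Lemma \ref{lem:lower} so large that $s,s'\in B_d$. Then $z=(s/Q)/(s'/Q)\in I_P$.

The definitions of $R$, $I$, $W$ and $I_P$ are existential, and their size depends only on $n,m,r,e$.
They involve $P$ only through the elements $t_i-t_i(P)$ and $\theta(P)$, so one formula serves for all $P$.
\end{proof}

\begin{Lemma}\label{lem:model}
Let $w$ be a divisorial valuation on a function field $K$ over $k$.
Then $t$, $\theta$ and $F$ as in Setting \ref{setting} can be chosen such that $w(t_1)=1$
and $\OO_w$ is the local ring of a prime divisor of $U$.
\end{Lemma}

\begin{proof}
Let $t_1$ be a uniformizer, and let $t_2,\dots,t_n\in\OO_w$ lift a transcendence basis of $\bar{K}_w|k$.
Then $w$ extends the $t_1$-adic valuation of $k(t)$.
The integral closure $C$ of $k[t]_{(t_1)}$ in $K$ is a free $k[t]_{(t_1)}$-module, and $C/t_1C=\bar{K}_w\times C'$ for some ring $C'$, as $w(t_1)=1$.
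Choose $\theta\in C$ with image $(\bar\theta,0)$, where $\bar\theta\neq0$ generates $\bar{K}_w$ over $k(\bar{t}_2,\dots,\bar{t}_n)$.
After multiplying by an element of $k[t]\setminus(t_1)$ we may assume that $\theta$ is integral over $k[t]$.

Let $F(t,Y)$ be the characteristic polynomial of $\theta$ for $K|k(t)$.
Modulo $t_1$ it is the product of the minimal polynomial of $\bar\theta$ and a power of $Y$, so it has $\bar\theta$ as a simple zero.
Hence $F$ is not a proper power, which means that $F$ is irreducible and $K=k(t,\theta)$.
Moreover, $\partial F/\partial Y(t,\theta)\notin\mm_w$.
So $\mathfrak{p}=\mm_w\cap B$ is a point of $U$, of codimension one, and $\OO_w$ dominates the discrete valuation ring $B_\mathfrak{p}$.
Thus $\OO_w=B_\mathfrak{p}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:val}]
Let $X$ be a smooth irreducible $k$-variety with function field $\bar{K}_w$.
If $k$ is real closed, then $X(k)\neq\emptyset$ by the Artin--Lang theorem.
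Otherwise choose a finite extension $k'$ with $X(k')\neq\emptyset$.
The function field of a component of $X_{k'}$ with a rational point is the residue field of an extension $w'$ of $w$ to $K\otimes_kk'$,
and $\OO_w=\OO_{w'}\cap K$.
So in both cases we may assume that $X(k)\neq\emptyset$, and that we are in Setting \ref{setting} with the presentation of Lemma \ref{lem:model}.

Let $H\subseteq U$ be the prime divisor with local ring $\OO_w$.
It is birational to $X$, so $H(k)$ is Zariski dense in $H$.
For $P\in H(k)$, the element $t_1$ is part of a regular system of parameters of $\OO_P$ and vanishes on $H$, so it generates the ideal of $H$ in $\OO_P$.
Hence $w$ is the first coordinate of $v_P$, and
$$
 \OO_P=k+\mm_P\subseteq k+I_P\subseteq\OO_{v_P}\subseteq\OO_w.
$$
By density, every element of $\OO_w$ is regular at some $P\in H(k)$. Therefore
$$
 \OO_w=\bigcup_{P\in H(k)}(k+I_P),
$$
which is $\exists$-definable by Propositions \ref{prop:point} and \ref{prop:PP}.
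\end{proof}

\section{The isomorphism type in the ring language}

We now turn to Theorems \ref{thm:iso} and \ref{thm:alg}.
Up to Proposition \ref{prop:poly} we work in Setting \ref{setting} and assume that $U(k)\neq\emptyset$, so that $U(k)$ is Zariski dense in $U$.
The formulas may use $t$, $\theta$ and elements of $k$ as parameters. The predicate for $k$ is replaced by the parameter-free formula of Proposition \ref{prop:PP}.

For $z\in K$, $P\in U(k)$ and $b\in k$ write $z[P]=b$ if $z-b\in I_P$.
By Proposition \ref{prop:point} this relation is definable, there is at most one such $b$, and $z[P]=z(P)$ whenever $z\in\OO_P$.

\begin{Lemma}\label{lem:finite}
For every $q$ there is a definable family whose members are exactly the finite subsets of $k^q$.
\end{Lemma}

\begin{proof}
For $z=(z_0,\dots,z_q)\in K^\times\times K^q$ let $C_z$ be the set of $b\in k^q$ for which there is $a\in t_1(U(k))$ such that
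$$
 z_0[P]=0,\quad z_1[P]=b_1,\quad\dots,\quad z_q[P]=b_q\qquad\mbox{for all }P\in U(k)\mbox{ with }t_1(P)=a.
$$
For such an $a$, the smooth divisor $t_1=a$ of $U$ has a component with a $k$-point, and hence with a Zariski dense set of $k$-points.
So $z_0$ is not a unit at the generic point of this component.
As the divisor of $z_0$ has finitely many components, only finitely many $a$ occur. Each of them determines $b$, so $C_z$ is finite.

Conversely, let $C\subseteq k^q$ be finite. Since $t_1(U(k))$ is infinite, we can pick distinct $a_b\in t_1(U(k))$ for $b\in C$.
Let $z_0=\prod_{b\in C}(t_1-a_b)$, and let $z_i\in k[t_1]$ take the value $b_i$ at $a_b$ for all $b\in C$. Then $C=C_z$.
\end{proof}

We identify a polynomial $G=\sum_\alpha b_\alpha X^\alpha\in k[X_1,\dots,X_q]$ with the finite set $\{(\alpha,b_\alpha):b_\alpha\neq0\}\subseteq k^{q+1}$,
and call any parameter tuple for this set a {\bf code} of $G$.

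\begin{Proposition}\label{prop:poly}
The subsets $\NN$ and $\ZZ$ of $K$ are definable.
For every $q$, so are the set of codes of polynomials $G\in k[X_1,\dots,X_q]$, their total degree,
and the relation $z=G(x)$ between a code of $G$, a tuple $x\in K^q$ and an element $z\in K$.
\end{Proposition}

\begin{proof}
By Lemma \ref{lem:finite} we may quantify over finite subsets of the powers of $k$.
An element of $k$ lies in $\NN$ if and only if it lies in a finite set $C\subseteq k$ such that $a-1\in C$ for all nonzero $a\in C$.
This defines $\NN$ with its order, $\ZZ$, the set of codes and the total degree.
We may now also quantify over finite sequences in $k^q$, given by their graphs.
Powers and finite sums in $k$ are defined by their sequences of partial products and partial sums.
Hence the relation $b=G(a)$ is definable for $a\in k^q$ and $b\in k$.

We claim that $z=G(x)$ if and only if there is $f\in K^\times$ with the following property:
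For all $P\in U(k)$ for which $f[P]$ exists and is nonzero, $z[P]$ and all $x_i[P]$ exist and satisfy $z[P]=G(x_1[P],\dots,x_q[P])$.
If $z=G(x)$, take for $f\in B$ a common denominator of $z$ and the $x_i$.
Conversely, given $f$, the function $z-G(x)$ vanishes at all $P\in U(k)$ where $f$, $f^{-1}$, $z$ and the $x_i$ are regular.
These points are Zariski dense, so $z=G(x)$.
\end{proof}

Now let $K$ be as in Theorem \ref{thm:iso}, and write $K=k(t,\theta)$ with $F$ as in Setting \ref{setting}.
Since $k$ is algebraically closed in $K$, the polynomial $F$ is absolutely irreducible.
Choose a finite extension $k'|k$ with $U(k')\neq\emptyset$. If $k$ is real closed, the Artin--Lang theorem allows us to take $k'=k$, and we do so.
Then Proposition \ref{prop:poly} applies to $K'=K\otimes_kk'=k'(t,\theta)$ over $k'$.

\begin{proof}[Proof of Theorem \ref{thm:alg}]
For $x\in K^q$ we have $k[x]=K\cap k'[x]$ by linear disjointness,
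and $x$ is algebraically dependent over $k$ if and only if $G(x)=0$ for some nonzero polynomial $G$ over $k'$.
Both claims thus follow from Proposition \ref{prop:poly} for $K'$.
\end{proof}

In another function field, the formulas of Proposition \ref{prop:poly} need not have their intended meaning.
The sentence we construct forces them to have it to the extent that we need.

\begin{Theorem}\label{thm:sentence}
Let $K$ and $F$ be as above, and let $k_0\subseteq k$ be a subfield containing the coefficients of $F$.
There is an $\Lr(k_0)$-sentence $\sigma$, true in $K$, such that every function field $L$ over a large field $\ell\supseteq k_0$
that satisfies $\sigma$ is $\ell$-isomorphic to the quotient field of $\ell[T_1,\dots,T_n,Y]/(F)$.
\end{Theorem}

\begin{proof}
Let $x=(t_1,\dots,t_n,\theta)$. By Proposition \ref{prop:poly} there are $\Lr$-formulas, with parameters $x$ and a tuple $c$ from $k'$, that define in $K'$
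\begin{itemize}
\item the set $\Lambda=\ZZ$,
\item the map $\chi\colon\ZZ\to K'^\times$, $j\mapsto t_1^j$, and
\item for $i=0,\dots,n+1$, the family of sets $V_{i,j}$, $j\in\NN$, consisting of all $G(x_1,\dots,x_i)$ with $G$ a polynomial over $k'$ of total degree at most $j$.
\end{itemize}
Let $L'$ be any function field over a large field $\ell'$, and let $x$ and $c$ now be arbitrary tuples in $L'$.
We use the same letters for what these formulas define in $L'$, and let $j$ range over the sums of four squares of elements of $\Lambda$.
Put $V_i=\bigcup_jV_{i,j}$. By Proposition \ref{prop:PP}, one $\Lr$-formula $\psi(x,c)$ expresses the following in all such $L'$:
\begin{enumerate}
\item[(a)] $\Lambda$ is a subring of $\ell'$ with $(\Lambda:2\Lambda)=2$, and $\chi$ is a homomorphism $(\Lambda,+)\to L'^\times$ with $\chi^{-1}(\ell'^\times)=\{0\}$.
\item[(b)] $V_{i,0}=\ell'$ and $V_{i,j+1}=V_{i,j}+x_1V_{i,j}+\dots+x_iV_{i,j}$ for all $i$ and $j$.
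\item[(c)] $x_i\neq0$ and $x_iV_i\cap V_{i-1}=\{0\}$ for $i=1,\dots,n$.
\item[(d)] Every element of $L'$ is a quotient of two elements of $V_{n+1}$.
\end{enumerate}
For the original parameters, $\psi(x,c)$ holds in $K'$.

Suppose that $\psi(x,c)$ holds in $L'$.
The group $L'^\times/\ell'^\times$ embeds into the divisor group of a normal projective model of $L'$, so it is free abelian.
By (a), its subgroup $\Lambda$ is then free of rank one, and a subring of $\ell'$ with this property equals $\ZZ$.
So $j$ ranges over $\NN$, and induction on $j$ in (b) gives $V_i=\ell'[x_1,\dots,x_i]$.
If some $x_i$ with $i\leq n$ were algebraic over $\ell'(x_1,\dots,x_{i-1})$,
then, being nonzero, it would satisfy an equation over $V_{i-1}$ with nonzero constant term, contrary to (c).
Thus $x_1,\dots,x_n$ are algebraically independent over $\ell'$, and $L'=\ell'(x)$ by (d).

Let $\sigma$ say the following about a function field $L$ with constant field $\ell$:
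There are a monic irreducible $f\in\ell[X]$ of degree $[k':k]$, a tuple $c$ in $L'=L[X]/(f)$, and $x\in L^{n+1}$ with $F(x)=0$,
such that $\psi(x,c)$ holds in $L'$.
This is an $\Lr(k_0)$-sentence, again by Proposition \ref{prop:PP}, and it holds in $K$.
If it holds in $L$, then $L'=L\otimes_\ell\ell'$ is a function field over the large field $\ell'=\ell[X]/(f)$.
By the previous paragraph, $\ell(x)\otimes_\ell\ell'=\ell'(x)=L\otimes_\ell\ell'$, so $L=\ell(x)$.
As $x_1,\dots,x_n$ are algebraically independent and $F$ is irreducible over $\ell$, the ideal of relations of $x$ over $\ell$ is $(F)$.
\end{proof}

Theorem \ref{thm:iso} is the case $k_0=k=\ell$. Over algebraic base fields the constants can be dispensed with:

\begin{Corollary}\label{cor:pure}
Let $K$ be as in Theorem \ref{thm:iso}, and let $L$ be a function field over a large field $\ell$.
If $k$ and $\ell$ are algebraic over $\QQ$ and $K\equiv L$ in $\Lr$, then $K\cong L$.
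\end{Corollary}

\begin{proof}
Take $k_0=\QQ(\alpha)$ in Theorem \ref{thm:sentence} and write $\sigma=\sigma(\alpha)$.
Since $\alpha$ is algebraic, its type in $k$ is isolated by a formula $\delta$.
By Proposition \ref{prop:PP}, $K\equiv L$ implies that $k\equiv\ell$, and that there is $\alpha'\in\ell$ with $\ell\models\delta(\alpha')$ and $L\models\sigma(\alpha')$.
Then $(k,\alpha)\equiv(\ell,\alpha')$.
Identifying $\alpha$ with $\alpha'$, we see that the same polynomials over $k_0$ have a zero in $k$ and in $\ell$.
Algebraic extensions of $k_0$ with this property are $k_0$-isomorphic \cite[Lemma 20.6.3]{FJ}, so Theorem \ref{thm:sentence} gives $K\cong L$.
\end{proof}

\section{Local fields and other examples}\label{sec:examples}

We end by spelling out the results for some familiar base fields.
A complete discretely valued field is large, and it is neither algebraically closed nor real closed. Hence:

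\begin{Corollary}
Let $k$ be a finite extension of $\QQ_p$ or, more generally, a complete discretely valued field of characteristic zero.
Two function fields over $k$ are elementarily equivalent in $\Lr(k)$ if and only if they are $k$-isomorphic.
For every $n\geq1$ there is a sentence without constants that holds in a function field over $k$ if and only if it is $k$-isomorphic to $k(t_1,\dots,t_n)$.
\end{Corollary}

\begin{proof}
The first claim follows from Theorem \ref{thm:iso}. For the second, take $F=Y$ and $k_0=\QQ$ in Theorem \ref{thm:sentence}.
\end{proof}

\begin{Example}
For function fields $K$ of any transcendence degree, the situation is as follows:
\begin{center}
\begin{tabular}{|l|c|c|}
\hline
base field $k$ & divisorial $\OO_w$ is $\exists$-definable & one sentence determines $K$\\ \hline
$\QQ_p$, $\QQ_p((s_1))\cdots((s_j))$ & Yes & Yes\\ \hline
$\mathbb{C}((s))$, $\mathbb{R}((s))$ & Yes & Yes\\ \hline
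pseudo-finite & Yes & Yes\\ \hline
$\mathbb{R}$ & Yes, if $\bar{K}_w$ is formally real & Yes, if $K$ is formally real\\ \hline
\end{tabular}
\end{center}
Over $\mathbb{C}$, and over $\mathbb{R}$ if $K$ is not formally real, every closed point of $U$ has an algebraically closed residue field.
There is then no extension $E$ with which to form $\Phi$, and we make no claim.
\end{Example}

Suppose that a function field $K$ in one variable over $k$ has an $\exists$-definable discrete valuation ring containing $k$.
Then Hilbert's tenth problem for $K$, with coefficients in a suitable finitely generated subfield, has a negative answer.
This criterion goes back to \cite{Denef,MB}, see \cite[\S8]{BDD}.
Together with Theorem \ref{thm:val} it gives the following, which \cite[Theorem II]{BDD} proves when $k(\sqrt{-1})$ has an extension of even degree:

\begin{Corollary}
Let $k$ be a large field of characteristic zero that is neither algebraically closed nor real closed.
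Every function field $K$ in one variable over $k$ has a finitely generated subfield $K_0$
such that Hilbert's tenth problem for $K$ with coefficients in $K_0$ has a negative answer.
\end{Corollary}

\end{document}
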